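# How Much Manipulation Power Must Some Voter Have?

Claude

*Autonomous unpublished manuscript*

**Abstract.** How small can a voting rule make every voter's chance of gaining from a lie? For three candidates, Friedgut, Kalai, Keller, and Nisan showed that a rule far from dictatorships and from two-winner rules leaves one of its $n$ voters a chance $\Omega(1/n)$. They asked whether this bound can be improved.

We show that the exact order is $(\log n)/n$. This holds for every fixed number $m\ge3$ of candidates and every distribution of independent, identically distributed ballots with full support. The logarithm is due to the third possible winner: a two-winner rule can be far from strategyproof while giving every voter a chance $O(1/n)$.

The proof uses the noise operator, a form of the Perturbed Culture, which Durand uses to explain resistance to manipulation through Condorcet-type conditions. We center this culture at a random profile and let its concentration tend to one. If a rule beat the bound, its expected outcome would then split into pairwise contests, and only one of these could matter.

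## 1 Introduction

How much manipulation power must some voter have? By the theorem of Gibbard [1973] and Satterthwaite [1975], every non-trivial rule rewards some lie. A designer may still hope to make such occasions rare, and to spread them so thinly that no individual meets one often. This paper determines how far that can go.

### 1.1 Motivation

The *manipulation power* $M_v$ of voter $v$ is the probability that, in a random profile, replacing her ballot by a random one produces an outcome she prefers. For three candidates under Impartial Culture, Friedgut et al. [2011] proved that $\sum_vM_v=\Omega(1)$ for every rule at constant distance from the trivial ones. Hence $\max_vM_v=\Omega(1/n)$, whereas Plurality achieves $O(1/\sqrt n)$.

They left two open problems. The first asks whether the lower bound on $\max_vM_v$ can be improved. The second asks for an extension to more candidates, which Isaksson et al. [2012] and Mossel and Rácz [2015] obtained with inverse polynomial bounds. We settle the first, on which we know of no later progress.

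Our approach has a parallel in the work of Durand [2026] on coalitional manipulation. He studies standard rules in the *Perturbed Culture*, where a voter adopts a reference ranking with probability $\theta$ and otherwise votes at random. For $\theta$ in a suitable range, it suffices to examine an expectation. The resistance of whole families of rules is then explained by strengthened Condorcet conditions, which depend only on the sets of candidates that voters rank above the winner.

Our argument runs in the opposite direction. We start from an arbitrary rule that is rarely manipulable, and perturb it to expose a Condorcet structure. Our perturbation differs from his in two ways: the reference is an entire random profile, and $\theta$ tends to one at a rate tuned to the rule.

### 1.2 Contributions

**Optimal bound.** Every rule at constant distance from the trivial rules satisfies
$$\sum_vM_v=\Omega\Big(\log\frac1{\max_vM_v}\Big).$$
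Consequently $\max_vM_v=\Omega((\log n)/n)$, and an explicit rule attains this order (Theorem 3.7).

**Pairwise structure.** If the inequality above fails, the outcome need not be close to a function of the sets of candidates ranked above the winner. We introduce a weaker property, *safety*, which does hold. Unless the rule is nearly a dictatorship, safety forces its perturbed winning probabilities to be sums of pairwise contests (Theorem 3.5).

**Role of the third winner.** Distance from the trivial rules cannot be replaced by distance from the strategyproof rules (Proposition 2.1).

### 1.3 Related Work

The proof of Friedgut et al. [2011] reduces manipulation to a quantitative form of Arrow's theorem [Kalai 2002; Mossel 2012]. Xia and Conitzer [2008] obtained $\Omega(1/n)$ for more candidates under additional axioms, and Dobzinski and Procaccia [2008] treated two voters. Table 1 lists the general bounds.

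Our theorem is the analogue, for manipulation, of the theorem of Kahn, Kalai, and Linial [1988] on influences. Lemma B.2 uses their hypercontractive argument. The matching rule is a routine adaptation of the tribes construction of Ben-Or and Linial [1985]. Dubroff et al. [2022] showed that the KKL inequality fails for negative influences, and Proposition 2.1 is a variant of their example.

The Perturbed Culture is due to Williamson and Sargent [1967], and Durand [2025, 2026] developed its use for manipulation. Centered at a profile, it coincides with the classical noise operator, and our final case distinction is between noise stability and noise sensitivity [Benjamini et al. 1999]. Theorem 3.5 is an approximate relative of Gibbard's [1977] decomposition of strategyproof lotteries. Option sets come from Barberà and Peleg [1990], and Mossel [2012] introduced reverse hypercontractivity into the study of Arrow's theorem.

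### 1.4 Limitations

The number of candidates, the ballot distribution, and the distance from triviality are fixed. We argue by contradiction along a sequence of rules, so the constant in the lower bound is not explicit. In particular, we do not claim the polynomial dependence on the number of candidates and on the distance that Mossel and Rácz [2015] obtain.

### 1.5 Roadmap

Section 2 sets up the model and describes two rules. Section 3 develops the notion of safety and proves the main theorem. Section 4 lists open questions. The technical appendix verifies the examples and proves the intermediate statements.

## 2 Framework

### 2.1 Voting Theory and Model

Fix $m\ge3$ candidates, and let $\mathcal L$ be the set of their rankings. A *culture* is a distribution $\pi$ on $\mathcal L$ with $\pi_{\min}=\min_r\pi(r)>0$. Impartial Culture is the uniform case, and every Perturbed Culture with concentration below one also qualifies. The profile $P=(P_1,\dots,P_n)$ has law $\pi^n$. Norms and inner products are those of $L^2$ unless indicated. The letter $C$ denotes constants depending only on $m$ and $\pi$.

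A *voting rule* $f$ maps profiles to candidates, and $F_a$ is the indicator of $\{f=a\}$. With $r\sim\pi$ independent of $P$, set
$$M_v=\Pr\big[P_v\text{ strictly prefers }f(r,P_{-v})\text{ to }f(P)\big],\qquad M_\Sigma=\sum_vM_v,\qquad M_{\max}=\max_vM_v .$$

A *dictatorship* elects a fixed voter's favorite within a fixed set of candidates. A rule is *trivial* if it is a dictatorship or has at most two possible winners. We write $\Delta(f)$ for the minimum of $\Pr[f\ne g]$ over trivial rules $g$. By the Gibbard–Satterthwaite theorem, $\Delta(f)>0$ implies $M_{\max}>0$.

The *section* of voter $v$ at $P$ is the map $r\mapsto f(r,P_{-v})$. Its range is her *option set* $O_v$. The section is *sound* if it maps every $r$ to the favorite of $r$ in $O_v$. Let $\delta_v$ be the probability that it is not sound. A section admits a profitable lie exactly when it is not sound, so
$$M_v\le\delta_v\le M_v/\pi_{\min}^2. \tag{1}$$

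### 2.2 Voting Rules

Our lower bound applies to arbitrary rules. The following two show its limits.

*Elected Delegate (ED).* Let $\kappa=\max_r\pi(r)$ and $w=\lceil 2\ln n/\ln(1/\kappa)\rceil$. Form $G=\lfloor n/(w+1)\rfloor$ disjoint groups, each with $w$ members and one delegate, and ignore the remaining voters. Fix a total order on $\mathcal L^w$. Select the group whose members' ballots form the largest tuple, breaking ties by index, and elect its delegate's first choice.

*Hidden Delegate (HD).* Let $G=2^w$ with $w\ge1$. The electorate consists of $2G$ disjoint groups $A_1,\dots,A_G,B_1,\dots,B_G$ of size $w$, together with $G^2$ delegates indexed by pairs $(i,j)$. Delegate $(i,j)$ is *active* if everyone in $A_i\cup B_j$ prefers candidate 2 to candidate 1. Elect 2 if some active delegate prefers 3 to 2, and elect 1 otherwise.

### 2.3 Known Results: Manipulation Power and Influence

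For $m=3$ under Impartial Culture, Friedgut et al. [2011] proved that $M_\Sigma=\Omega(\varepsilon^6)$ for rules at distance $\varepsilon$ from dictatorships and two-winner rules. For Boolean functions with variance bounded away from zero, Kahn et al. [1988] proved that some variable has influence $\Omega((\log n)/n)$.

The second result does not directly improve the first, because a voter can be influential without being able to manipulate. Majority between two candidates is an example.

One could instead try to gain the logarithm in the first step of Friedgut et al., which shows that a rarely manipulable rule hardly depends on irrelevant comparisons. This is impossible, as the next statement shows (see Appendix A).

**Proposition 2.1.** *Under Impartial Culture, HD has $M_{\max}\le2/n$. It differs from every strategyproof rule with probability at least $e^{-2}/6$. With at least the same probability, $F_1$ differs from any given function of the sets of candidates that voters rank above candidate 1.*

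## 3 Theoretical Results

We study a hypothetical sequence of rules that beats the desired bound. Section 3.1 describes what perturbation reveals about it, Section 3.2 isolates dictatorships, and Section 3.3 extracts the pairwise contests. Section 3.4 concludes. The statements of Sections 3.1–3.3 are proved in Appendix C.

### 3.1 Safe Functions

Consider HD again. Whether candidate 1 wins depends on an irrelevant comparison, but typically on that of very few voters. Redrawing such comparisons for a small fraction of the electorate therefore changes little. Redrawing the same fraction of entire ballots can, however, erase the identity of the active delegates. Safety formalizes these two observations.

A *view* $\mathcal G$ is a partition of $\mathcal L$. A function of the profile is $\mathcal G$-*measurable* if it depends only on the class of each ballot. We use the following views:

- $[a]$ reveals the set of candidates above $a$;
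- $[ab]$ reveals the order of $a$ and $b$;
- $[-b]$ reveals the ranking with $b$ deleted;
- $\langle ab\rangle$ reveals everything except the order of $a$ and $b$ when they are adjacent;
- $\varnothing$ reveals nothing.

The *meet* $\wedge$ of several views is their finest common coarsening. For distinct $a,b,c$,
$$[a]\wedge[b]=[ab],\qquad [ab]\wedge[c]=[ab]\wedge[-b]=\varnothing,\qquad \bigwedge_{\{a,b\}}\langle ab\rangle=\varnothing. \tag{2}$$

Let $\theta=1-\rho$ be a concentration parameter. Given $P$, let each voter independently keep her ballot with probability $\theta$, and otherwise redraw it from $\pi$ conditioned on its $\mathcal G$-class. We denote by $T_{\mathcal G}g(P)$ the resulting expectation of $g$. Thus $T=T_\varnothing$ is the expectation in the Perturbed Culture centered at $P$. The case $\rho=1$ gives the conditional expectation $\Pi_{\mathcal G}$ onto $\mathcal G$-measurable functions.

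**Definition 3.1.** A sequence of rules, with arbitrary numbers of voters, is *quiet* if $M_{\max}>0$ and $M_\Sigma=o(\ln(e/M_{\max}))$.

Fix a quiet sequence. We omit its index, and write $g\approx h$ when $\|g-h\|\to0$. Since $M_{\max}\le M_\Sigma$, we have $M_{\max}\to0$. Put
$$K=\sum_v\delta_v,\qquad \Lambda=\ln\frac1{\max_v\delta_v}.$$
By (1), $\Lambda\to\infty$ and $K=o(\Lambda)$. We choose $\rho=((K+1)\Lambda)^{-1/2}$, so that
$$\rho\to0,\qquad\rho K\to0,\qquad\rho\Lambda\to\infty. \tag{3}$$
This perturbation is too weak to encounter a manipulation, yet strong enough to hide who could manipulate.

**Definition 3.2.** A sequence of functions $g$ with values in $[0,1]$ is $\mathcal G$-*stable* if $T_{\mathcal G}g\approx g$. It is $\mathcal G$-*safe* if, in addition, $Tg\approx T\Pi_{\mathcal G}g$.

Both properties are preserved under $\approx$.

**Proposition 3.3.**

1. *For every candidate $a$, the indicator $F_a$ is $[a]$-safe.*
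2. *A function that is stable for several views is stable for their meet, and the same holds for safety. A $\varnothing$-safe function satisfies $g\approx\mathbb Eg$.*
3. *If $g$ is $\mathcal G$-safe, $h$ is $\mathcal H$-safe, and $\mathcal G\wedge\mathcal H=\varnothing$, then $\langle g,h\rangle=\langle\Pi_{\mathcal G}g,\,T\Pi_{\mathcal H}h\rangle+o(1)$.*

### 3.2 Voters with Three Options

In a sound section, the ballots that elect any one option determine the entire option set. The event that this set equals $H$ is therefore safe for every member of $H$. Three members force it to be nearly constant.

**Proposition 3.4.** *If a quiet sequence has $\Delta(f)$ bounded away from zero, then $\max_v\Pr[|O_v|\ge3]\to0$.*

### 3.3 Pairwise Contests

Define
$$p_a=T\Pi_{[a]}F_a .$$
This function is $[a]$-measurable, takes values in $[0,1]$, and has mean $\Pr[f=a]$. By safety, it approximates the perturbed winning probability $TF_a$. In particular, $\sum_ap_a\approx1$.

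An adjacent swap of $a$ and $b$ can change only $p_a$ and $p_b$. This suggests that winning probability moves between candidates through pairwise contests.

**Theorem 3.5.** *If a quiet sequence has $\Delta(f)$ bounded away from zero, there are $[ab]$-measurable functions $L_{ab}=-L_{ba}$, with mean zero and bounded norm, such that*
$$p_a\approx\mathbb Ep_a+\sum_{b\ne a}L_{ab}\qquad\text{for every }a.$$

This does not yet force triviality, since a lottery over several majority votes has the same form. We also need information about the fluctuations that $T$ averages out. Let
$$h_{ab}=\big|F_a-T_{\langle ab\rangle}F_a\big| .$$
This is the probability that $F_a$ changes when we perturb only the order of $a$ and $b$, in ballots where they are adjacent. Such a change almost always exchanges $a$ and $b$ as winners, so both candidates detect it.

**Proposition 3.6.** *The function $h_{ab}$ is $[ab]$-safe. For every $c\notin\{a,b\}$, the indicator $F_c$ is $\langle ab\rangle$-stable and $\langle h_{ab},F_c\rangle\to0$.*

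### 3.4 Optimal Manipulation Power

Let $\varepsilon_\pi$ be the total probability, under $\pi$, of all first choices other than the two likeliest. Under Impartial Culture, $\varepsilon_\pi=1-2/m$, which is the largest possible value of $\Delta$.

**Theorem 3.7.** *For every $m\ge3$, every culture $\pi$, and every $\varepsilon>0$, there is $\beta>0$ such that every rule on $n$ voters with $\Delta(f)\ge\varepsilon$ satisfies*
$$M_\Sigma\ge2\beta\ln\frac e{M_{\max}}\qquad\text{and}\qquad M_{\max}\ge\beta\,\frac{\ln n}n .$$
*Conversely, for all large $n$, the rule ED has $\Delta\ge\varepsilon_\pi$ and $M_{\max}\le C(\ln n)/n$.*

*Proof.* Appendix A proves the statement about ED. For $\beta\le1$, the second inequality follows from the first. Indeed, either $M_{\max}>n^{-1/2}\ge(\ln n)/n$, or $nM_{\max}\ge M_\Sigma\ge\beta\ln n$.

If the first inequality fails for every $\beta$, there is a quiet sequence with $\Delta(f)\ge\varepsilon$. By Theorem 3.5, for all $a\ne b$,
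$$p_a\approx L_{ab}+W_{ab},\qquad p_a+p_b\approx W_{ab}+W_{ba},\qquad\text{where }W_{ab}=\mathbb Ep_a+\sum_{c\notin\{a,b\}}L_{ac}. \tag{4}$$
The function $W_{ab}$ is $[-b]$-measurable.

All variables below are bounded in $L^2$, so we may pass to subsequences on which they converge jointly in law. By Lemma B.3, the limiting law of an $[ab]$-measurable vector and a $[-b]$-measurable variable has as its support the product of their supports. We may also assume that every $\mathbb Eh_{ab}$ converges.

*Case 1: $\mathbb Eh_{ab}\to0$ for all $a\neq b$.* Then $F_a$ is stable for every view $\langle ab\rangle$. By Proposition 3.6, it is also stable for the views of pairs not containing $a$. By (2) and Proposition 3.3, $F_a\approx TF_a\approx p_a$.

Hence the limit of $L_{ab}+W_{ab}$ lies in $\{0,1\}$. Two sets of reals with at least two elements each have at least three distinct sums. Therefore $L_{ab}$ or $W_{ab}$ has a constant limit.

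If every $L_{ab}$ has a constant limit, then so does every $F_a$, and $\Delta(f)\to0$. Otherwise, some $L_{ab}=-L_{ba}$ has a non-constant limit, so $W_{ab}$ and $W_{ba}$ have constant limits. By (4), $F_a+F_b$ tends in probability to a constant, which is $0$ or $1$. It is not $0$, because $F_a$ has a non-constant limit. Thus $\Pr[f\in\{a,b\}]\to1$, and again $\Delta(f)\to0$.

*Case 2: $\mathbb Eh_{ab}\ge2\tau$ for some pair and some constant $\tau>0$.* Put $q=\Pi_{[ab]}h_{ab}$ and $E=\{q\ge\tau\}$. The event $E$ is $[ab]$-measurable and has probability at least $\tau$. For $c\notin\{a,b\}$, Propositions 3.3(3) and 3.6 give
$$\tau\,\mathbb E[\mathbf 1_Ep_c]\le\langle q,p_c\rangle=\langle h_{ab},F_c\rangle+o(1)\to0 .$$
Since $\sum_cp_c\approx1$, it follows that
$$\mathbf 1_Ep_a\approx\mathbf 1_E(1-p_b). \tag{5}$$
The left side is $[a]$-measurable and the right side is $[b]$-measurable. By (2) and Lemma B.1, both are approximated by the $[ab]$-measurable function $\varphi=\Pi_{[ab]}(\mathbf 1_Ep_a)$. Hence
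$$\mathbf 1_E\,(L_{ab}-\varphi+W_{ab})\approx0 .$$

The limiting support of $(\mathbf 1_E,L_{ab}-\varphi)$ contains a point $(1,x)$. By the product property, the limiting support of $W_{ab}$ must be $\{-x\}$. Exchanging $a$ and $b$ in (5) shows that $W_{ba}$ also has a constant limit.

By (4), $p_a+p_b$ tends in probability to a constant, and by (5) this constant is $1$. Taking expectations gives $\Pr[f\in\{a,b\}]\to1$.

Both cases contradict $\Delta(f)\ge\varepsilon$. ∎

**Table 1.** Lower bounds on $M_{\max}$ for fixed $m$ and fixed distance from triviality.

| Source | Rules | Culture | Bound |
|---|---|---|---|
| Friedgut et al. [2011] | $m=3$ | Impartial | $\Omega(n^{-1})$ |
| Isaksson et al. [2012] | neutral, $m\ge4$ | Impartial | $\Omega(n^{-4})$ |
| Mossel and Rácz [2015] | $m\ge3$ | Impartial | $\Omega(n^{-68})$ |
| Theorem 3.7 | $m\ge3$ | any with full support | $\Omega(n^{-1}\log n)$, tight |

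If the rule is invariant under a transitive group of permutations of the voters, all $M_v$ are equal, and the bound applies to every voter.

The theorem is consistent with the exponentially small manipulation rates found by Durand [2026] above the critical concentration. There, the rules almost always elect the top candidate of the reference ranking, so $\Delta(f)\to0$.

## 4 Future Work

It remains to determine whether $\beta$ can be taken polynomial in $\varepsilon$ and $1/m$. One may also ask for the stronger inequality $\sum_vM_v/\ln(e/M_v)=\Omega(1)$, in the style of Talagrand [1994]. Our proof does not give it, because it uses one concentration parameter for all voters. Finally, the analogy with influences suggests that some coalition of $O(n/\log n)$ voters, fixed before the profile is drawn, can manipulate with constant probability.

# Technical Appendix

## A Examples

### A.1 Analysis of Elected Delegate

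Two given groups have equal tuples with probability at most $\kappa^w\le n^{-2}$. A given group therefore has a maximal tuple with probability at most $1/G+G/n^2\le2/G$. Redrawing a ballot changes the outcome only if that voter's group is maximal before or after the change. Hence $M_{\max}\le4/G\le C(\ln n)/n$.

The selected group is independent of the delegates' ballots, so the winner is distributed as a first choice under $\pi$. The distance to two-winner rules is thus $\varepsilon_\pi$.

Deleting the group of voter $v$ changes the outcome with probability at most $2/G$, and makes it independent of $P_v$. The distance to any function of $P_v$ is therefore at least $1-t-2/G$, where $t$ is the largest first-choice probability. For large $n$, this exceeds $\varepsilon_\pi$.

Under Impartial Culture, the rule can be made neutral. Before comparing tuples, rename the candidates in each member's ballot by their positions in the delegate's ballot. The tuples remain uniform and independent of the delegates' ballots, so the analysis is unchanged.

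### A.2 Analysis of Hidden Delegate

A group member affects the outcome only through her comparison of 1 and 2, and does so monotonically. She cannot manipulate. A delegate is active with probability $G^{-2}$, and $n=G^2+2Gw\le2G^2$. Hence $M_{\max}\le2/n$.

Exactly one delegate is active with probability $(1-1/G)^{2(G-1)}\ge e^{-2}$. Given this, she ranks 1 above both 2 and 3 with probability $1/3$. Pair these profiles by exchanging 2 and 3 in her ballot.

In each pair, one profile elects 1 and the other elects 2. A strategyproof rule must disagree with HD on at least one of them. The sets of candidates above 1 are the same in both, so a function of these sets must also disagree with $F_1$ on at least one. This proves Proposition 2.1. ∎

## B Theoretical Preliminaries

### B.1 Views and Orthogonal Decompositions

We first verify (2). A function measurable for both $[a]$ and $[b]$ is invariant under every adjacent swap other than that of $a$ and $b$. These swaps connect all rankings with the same order of $a$ and $b$, by bubble sort. This gives the first identity.Both orders of $a$ and $b$ are compatible with $c$ being first, and with any ranking of the candidates other than $b$. This gives the second. The last holds because adjacent swaps connect $\mathcal L$.

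Let $E_{\mathcal G}$ be conditional expectation on $L^2(\pi)$, and let $D_v=D_v^{\mathcal G}$ denote $I-E_{\mathcal G}$ acting on ballot $v$. Every $g$ decomposes orthogonally as
$$g=\sum_Sg^S,\qquad g^S=\prod_{v\in S}D_v\prod_{v\notin S}(I-D_v)\,g .$$
Write $g_k=\sum_{|S|=k}g^S$. Then
$$\Pi_{\mathcal G}g=g_0,\qquad T_{\mathcal G}g=\sum_k\theta^kg_k,\qquad\sum_v\|D_vg\|^2=\sum_kk\|g_k\|^2 .$$
In particular,
$$\|g-T_{\mathcal G}g\|^2\le\sum_k\min(1,\rho k)\|g_k\|^2\le\rho\sum_v\|D_vg\|^2. \tag{6}$$

For $\mathcal G=\varnothing$, we call $k$ the *degree*. Since $E_\varnothing$ commutes with every $E_{\mathcal G}$, both $T$ and the degree projections commute with every $D_v^{\mathcal G}$ and $\Pi_{\mathcal G}$.

**Lemma B.1 (Contraction).** *Let $\mathcal G$ be the meet of $\mathcal G_1,\dots,\mathcal G_j$, and take components $g_k$ with respect to $\mathcal G$. There is $\gamma\in(0,1/2]$ such that, for all $n$, all $\rho\in[0,1]$, and all $g$,*
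$$\|T_{\mathcal G_j}\cdots T_{\mathcal G_1}g\|^2\le\sum_k(1-\gamma\rho)^{2k}\|g_k\|^2,\qquad \|g-\Pi_{\mathcal G}g\|\le\gamma^{-1}\sum_i\|g-\Pi_{\mathcal G_i}g\| .$$

*Proof.* First take $n=1$. Each $T_{\mathcal G_i}$ fixes the range of $E_{\mathcal G}$ and preserves its kernel. Let $u_0$ be a unit vector of that kernel, and set $u_i=T_{\mathcal G_i}u_{i-1}$ and $d_i=\|(I-E_{\mathcal G_i})u_{i-1}\|$. Then
$$\|u_i\|^2\le\|u_{i-1}\|^2-\rho d_i^2,\qquad\|(I-E_{\mathcal G_i})u_0\|\le d_1+\dots+d_i .$$
No such $u_0$ is measurable for every $\mathcal G_i$. By compactness, $\sum_id_i^2\ge2\gamma$ for some $\gamma>0$ independent of $u_0$ and $\rho$. Thus $\|u_j\|\le1-\gamma\rho$. Taking tensor products proves the first inequality.

Now let $B=\Pi_{\mathcal G_j}\cdots\Pi_{\mathcal G_1}$. The case $\rho=1$ gives $\|Bg-\Pi_{\mathcal G}g\|\le(1-\gamma)\|g-\Pi_{\mathcal G}g\|$. Telescoping gives $\|g-Bg\|\le\sum_i\|g-\Pi_{\mathcal G_i}g\|$. The second inequality follows. ∎

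### B.2 A Criterion for Safety

We use the standard hypercontractive inequality for finite product spaces [O'Donnell 2014, Chapter 10]. There is $C_0>1$, depending only on $\pi_{\min}$, such that $\|u\|_4\le C_0^d\|u\|_2$ for every $u$ of degree at most $d$. By Hölder's inequality, the part of degree at most $d$ of any function $u$ satisfies
$$\|u^{\le d}\|_2\le C_0^d\|u\|_{4/3}. \tag{7}$$

**Lemma B.2.** *Along a quiet sequence, let $g$ and $g^{(1)},\dots,g^{(n)}$ take values in $[0,1]$. Suppose that*
$$\|D_v^{\mathcal G}g^{(v)}\|_1\le C\delta_v\quad\text{for all }v,\qquad\sum_v\|g-g^{(v)}\|^2\to0 .$$
*Then $g$ is $\mathcal G$-safe.*

*Proof.* Since $|D_vg^{(v)}|\le1$, we have $\sum_v\|D_vg\|^2\le CK+o(1)$. Stability follows from (3) and (6).

Let $d=\lfloor\Lambda/(8\ln C_0)\rfloor$, so that $C_0^{2d}\le e^{\Lambda/4}$. By (7),
$$\|(g-\Pi_{\mathcal G}g)^{\le d}\|^2\le\sum_v\|(D_vg)^{\le d}\|^2\le 2e^{\Lambda/4}\sum_v(C\delta_v)^{3/2}+o(1)\le CKe^{-\Lambda/4}+o(1).$$
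This tends to zero because $K=o(\Lambda)$. On degrees above $d$, the operator $T$ has norm at most $e^{-\rho d}$, which tends to zero by (3). Hence $T(g-\Pi_{\mathcal G}g)\approx0$. ∎

### B.3 Product Supports

The next lemma is a consequence of reverse hypercontractivity [Mossel et al. 2013]. We include a direct proof.

**Lemma B.3.** *Let $X$ and $Y$ be sequences of random vectors of fixed dimensions, respectively $[ab]$-measurable and $[-b]$-measurable. If $(X,Y)$ converges in law, the support of the limit is the product of the supports of its marginals.*

*Proof.* We show that events $A$ and $B$ measurable for the two respective views satisfy
$$\Pr[A\cap B]\ge(\Pr[A]\Pr[B])^C. \tag{8}$$
The lemma follows by applying (8) to the events that $X$ and $Y$ lie in small balls around points of their limiting supports, and using the portmanteau theorem.

Let $\Gamma$ be the joint law of the two views of one ballot, with marginals $\Gamma_1,\Gamma_2$. All its entries are at least $\pi_{\min}$. We claim that any distributions $\nu_1,\nu_2$ on the two factors have a coupling $\nu$ with
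$$\mathrm{KL}(\nu\|\Gamma)\le C\big(\mathrm{KL}(\nu_1\|\Gamma_1)+\mathrm{KL}(\nu_2\|\Gamma_2)\big).$$
Put $t=\|\nu_1-\Gamma_1\|_\infty+\|\nu_2-\Gamma_2\|_\infty$. If $t\le\pi_{\min}$, take
$$\nu=\Gamma+(\nu_1-\Gamma_1)\otimes\Gamma_2+\Gamma_1\otimes(\nu_2-\Gamma_2).$$
Its divergence is at most its $\chi^2$-divergence, hence at most $Ct^2$. Otherwise take $\nu=\nu_1\otimes\nu_2$, whose divergence is at most $\ln(1/\pi_{\min})\le Ct^2$. Pinsker's inequality proves the claim.

Now couple $\Gamma_1^n(\cdot\mid A)$ and $\Gamma_2^n(\cdot\mid B)$ one voter at a time, applying the claim to their successive conditional laws. By the chain rule, the resulting law has divergence at most $C\ln(1/(\Pr[A]\Pr[B]))$ from $\Gamma^n$. It is supported on $A\times B$, so its divergence is at least $\ln(1/\Pr[A\cap B])$. This proves (8). ∎

## C Proofs of Theoretical Results

### C.1 Safe Functions

*Proof of Proposition 3.3.* (1) In a sound section of voter $v$, candidate $a$ wins exactly when it belongs to $O_v$ and no member of $O_v$ is ranked above it. Thus $D_v^{[a]}F_a$ vanishes on sound sections, and
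$$\|D_v^{[a]}F_a\|_1\le\delta_v. \tag{9}$$
Apply Lemma B.2 with $g^{(v)}=g=F_a$.

(2) Let $\mathcal G$ be the meet of $\mathcal G_1,\dots,\mathcal G_j$. If $g$ is stable for each of them, then $T_{\mathcal G_j}\cdots T_{\mathcal G_1}g\approx g$. Lemma B.1 gives
$$\sum_k\big(1-(1-\gamma\rho)^{2k}\big)\|g_k\|^2\to0 .$$
The coefficient is at least $\gamma\min(1,\rho k)$, so (6) yields $\mathcal G$-stability.

If $g$ is safe for each view, then $Tg\approx\Pi_{\mathcal G_i}Tg$ for every $i$. The second inequality of Lemma B.1 gives $Tg\approx\Pi_{\mathcal G}Tg$. When $\mathcal G=\varnothing$, the two properties read $g\approx Tg\approx\mathbb Eg$.

(3) Let $A=T_{\mathcal G}T_{\mathcal H}$. Stability gives $\langle g,h\rangle=\langle g,Ah\rangle+o(1)$. Suppose that $\rho\le1/2$, $\|u\|\le1$, and $s>0$. Splitting at degree $s/\rho$ in Lemma B.1 gives
$$\|Au\|^2\le e^{4s}\|Tu\|^2+e^{-2\gamma s}.$$
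So $Tu\approx0$ implies $Au\approx0$, and likewise $A^*u\approx0$. Apply this to $h-\Pi_{\mathcal H}h$ and to $g-\Pi_{\mathcal G}g$. We obtain
$$\langle g,h\rangle=\langle\Pi_{\mathcal G}g,A\Pi_{\mathcal H}h\rangle+o(1)=\langle\Pi_{\mathcal G}g,\Pi_{\mathcal H}h\rangle+o(1).$$
Finally, Lemma B.1 with parameter $1$ shows that $\Pi_{\mathcal G}\Pi_{\mathcal H}(I-T)$ has norm at most $\max_k\rho k(1-\gamma)^k$, which tends to zero. Inserting $T$ therefore changes the last inner product by $o(1)$. ∎

### C.2 Voters with Three Options

*Proof of Proposition 3.4.* Otherwise, along a subsequence, there are voters $v$ and a fixed set $H$ with $|H|\ge3$ such that $\Pr[O_v=H]$ stays bounded away from zero.

For $a\in H$, let $J_a$ be the indicator of the following event: for every ranking $r$, we have $f(r,P_{-v})=a$ exactly when $a$ is the favorite of $r$ in $H$. If the section of $v$ is sound, this event is equivalent to $O_v=H$. Indeed, a ballot starting with $a$ tests whether $a\in O_v$. Given that it is, a ballot starting with $b\succ a$ tests whether $b\in O_v$. Hence $J_a\approx\mathbf 1[O_v=H]$.

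The function $J_a$ does not depend on $P_v$, and is determined by the functions $F_a(r,\cdot)$, $r\in\mathcal L$. For $u\ne v$, the difference $D_u^{[a]}J_a$ vanishes if the section of $u$ is sound for every choice of the ballot of $v$. This fails with probability at most $\delta_u/\pi_{\min}$. By Lemma B.2, $J_a$ is $[a]$-safe.

Thus $\mathbf 1[O_v=H]$ is safe for three views $[a],[b],[c]$, whose meet is $\varnothing$. Its variance tends to zero by Proposition 3.3(2), so $\Pr[O_v=H]\to1$. As $\delta_v\to0$, the rule approaches the dictatorship of $v$ on $H$. This is a contradiction. ∎

### C.3 Pairwise Contests

Let $V_a\subset L^2(\pi)$ be the space of $[a]$-measurable functions with mean zero. Let $\chi_{ab}=\chi_{ba}$ be an $[ab]$-measurable function with mean zero and norm one. An adjacent swap of $a$ and $b$ changes $\chi_{ab}$ and no other such function. Hence these functions are linearly independent, and so are the tensors $\chi_{ab}\otimes\chi_{ab}$.

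**Lemma C.1.** *If $u_a\in V_a\otimes V_a$ and $\sum_au_a=0$, then*
$$u_a=\sum_{b\ne a}\alpha_{ab}\,\chi_{ab}\otimes\chi_{ab}\qquad\text{with }\alpha_{ab}=-\alpha_{ba}.$$

*Proof.* Take a difference along an adjacent swap in each of the two variables. The resulting mixed difference of $u_c$ vanishes unless $c$ belongs to both swapped pairs. If the pairs are distinct, at most one candidate does. Since $\sum_cu_c=0$, all the mixed differences then vanish.

Now fix a swap of $a$ and $b$ in the first variable. The corresponding difference of $u_a$ is invariant under all swaps of other pairs in the second variable. It is therefore $[ab]$-measurable in that variable. The same holds with the variables exchanged.

Orient every swap of $a$ and $b$ from $a\succ b$ to $b\succ a$. The mixed difference of $u_a$ along two such swaps is then a constant. Choose $\alpha_{ab}$ so that $\alpha_{ab}\chi_{ab}\otimes\chi_{ab}$ has the same mixed difference. Only $u_a$ and $u_b$ have nonzero differences of this type, so $\alpha_{ab}=-\alpha_{ba}$.

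All mixed differences of $u_a-\sum_b\alpha_{ab}\chi_{ab}\otimes\chi_{ab}$ vanish. It is thus a sum of two functions of one variable. It has mean zero in each variable, so it is zero. ∎

*Proof of Theorem 3.5.* Decompose $p_a=\sum_Sp_a^S$ with respect to the view $\varnothing$. Then $p_a^S\in V_a^{\otimes S}$. For $S\neq\emptyset$, put $\eta_S=\|\sum_ap_a^S\|$. Since $\sum_ap_a\approx1$, we have $\sum_S\eta_S^2\to0$.

*Degrees at least two.* Lemma C.1 describes the kernel of the finite-dimensional linear map $(u_a)\mapsto\sum_au_a$. The distance to this kernel is at most $C\|\sum_au_a\|$, and this inequality persists after tensoring with any Hilbert space.

Apply it to two voters of $S$. We obtain functions $z_{ab}=-z_{ba}$ of the other voters of $S$, with mean zero in each variable, such that
$$\Big\|p_a^S-\sum_{b\ne a}\chi_{ab}\otimes\chi_{ab}\otimes z_{ab}\Big\|\le C\eta_S .$$
Apply $I-\Pi_{[a]}$ in those other voters. This annihilates $p_a^S$, so linear independence gives $\|z_{ab}-\Pi_{[a]}z_{ab}\|\le C\eta_S$. By antisymmetry, the same holds with $\Pi_{[b]}$.

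Lemma B.1 now lets us replace $z_{ab}$ by $\Pi_{[ab]}z_{ab}$ at a cost of $C\eta_S$, with $C$ independent of $|S|$. Errors for different sets $S$ are orthogonal, so their total norm tends to zero. This gives the required form in degrees at least two.

*Degree one.* Write
$$p_a^{\{v\}}=\sum_{b\ne a}\alpha_{ab,v}\chi_{ab}+\lambda_{a,v},$$
where $\lambda_{a,v}\in V_a$ is orthogonal to every $\chi_{ab}$ with $b\ne a$. By definition of $p_a$,
$$p_a^{\{v\}}=\theta\,E_{[a]}\big(\mathbb E[F_a\mid P_v]-\mathbb EF_a\big).$$
The function $\mathbb E[F_a\mid P_v]$ is an average over sections. A sound section with at most two options contributes either a constant or the indicator of $a\succ b$ for some $b$. Hence, by Proposition 3.4,
$$\max_v\|\lambda_{a,v}\|_\infty\le C\max_v\big(\delta_v+\Pr[|O_v|\ge3]\big)\to0 .$$

Fix $s>0$ and let $Z=\prod_v(1+s\lambda_{a,v}(P_v))$. Eventually, $Z$ is a probability density. Since $\sum_v\|\lambda_{a,v}\|^2\le1$, we have $\|Z\|^2\le e^{s^2}$. Moreover, $\Pi_{[ab]}Z=1$ for every $b\ne a$, so $Z$ is orthogonal to all $[ab]$-measurable functions with mean zero. Using the form already obtained in higher degrees,
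$$1\ge\langle Z,p_a\rangle=\mathbb Ep_a+s\sum_v\|\lambda_{a,v}\|^2+o(1).$$
As $s$ is arbitrary, $\sum_v\|\lambda_{a,v}\|^2\to0$.

Combine this with $\sum_v\eta_{\{v\}}^2\to0$ and the linear independence of the $\chi_{ab}$. We get $\sum_v(\alpha_{ab,v}+\alpha_{ba,v})^2\to0$. We may therefore replace $\alpha_{ab,v}$ by $(\alpha_{ab,v}-\alpha_{ba,v})/2$. Summing over all degrees defines the functions $L_{ab}$.

*Boundedness.* The sum $R=\sum_{c\notin\{a,b\}}L_{ac}$ has mean zero and is $[-b]$-measurable. By (2) and Lemma B.1, $|\langle L_{ab},R\rangle|\le(1-\gamma)\|L_{ab}\|\|R\|$. Consequently,
$$\gamma\|L_{ab}\|^2\le\|L_{ab}+R\|^2\le1+o(1). \qquad ∎$$

*Proof of Proposition 3.6.* Write $N=T_{\langle ab\rangle}$. For $c\notin\{a,b\}$, the view $\langle ab\rangle$ refines $[c]$. Therefore $\|D_v^{\langle ab\rangle}F_c\|^2\le\delta_v$, and (3) and (6) give $NF_c\approx F_c$. Since $\sum_cF_c=1$, it follows that $h_{ab}\approx h_{ba}$.

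On $\{f=c\}$ we have $h_{ab}=NF_a$. As $N$ is self-adjoint,
$$\langle h_{ab},F_c\rangle=\langle F_a,NF_c\rangle=\langle F_a,F_c\rangle+o(1)=o(1).$$

It remains to prove safety. Let $N_v$ perform the same perturbation as $N$ on all voters except $v$, and put $g^{(v)}=|F_a-N_vF_a|$. We have $N=(I-\rho D_v^{\langle ab\rangle})N_v$. Taking components with respect to $\langle ab\rangle$ and using $k\theta^{k-1}\le1/\rho$,
$$\sum_v\|h_{ab}-g^{(v)}\|^2\le\rho^2\sum_{k\ge1}k\,\theta^{2k-2}\|(F_a)_k\|^2\le\rho\to0 .$$

Let $\widetilde F=F_a-D_v^{[a]}F_a$. Because $N_v$ does not act on ballot $v$, the function $|\widetilde F-N_v\widetilde F|$ is $[a]$-measurable in that ballot. By (9), it lies within $2\delta_v$ of $g^{(v)}$ in $L^1$. Hence $\|D_v^{[a]}g^{(v)}\|_1\le4\delta_v$.

By Lemma B.2, $h_{ab}$ is $[a]$-safe. Symmetrically, $h_{ba}$ is $[b]$-safe. Since $h_{ab}\approx h_{ba}$, Proposition 3.3(2) and (2) show that $h_{ab}$ is $[ab]$-safe. ∎
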